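\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{times}

\newcommand{\ceil}[1]{\lceil{#1}\rceil}
\newcommand{\floor}[1]{\lfloor{#1}\rfloor}
\newcommand{\eps}{\varepsilon}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\lcp}{\mathrm{lcp}}
\newcommand{\Rect}{\mathrm{Rect}}
\newcommand{\Bx}{\mathrm{Box}}
\newcommand{\Left}{\mathrm{Left}}
\newcommand{\LcpX}{\mathrm{LcpX}}
\newcommand{\LcpY}{\mathrm{LcpY}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\noindent\textit{Proof.} }{\mbox{}\hfill$\Box$\par\medskip}

\title{Optimal Randomized Planar Orthogonal\\ Range Emptiness and Counting Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  A range emptiness query asks whether an axis-aligned rectangle
  contains any of $n$ given points in the plane. For points in rank
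  space the optimal query time is $\Theta(\lg\lg n)$. The smallest
  data structure known to attain it occupies $O(n\lg\lg n)$ words,
  and the fastest known one of linear size takes $O(\lg^\eps n)$
  time. We show that this tradeoff disappears for Monte Carlo data
  structures. On a RAM with logarithmic word size, $n\lg n+o(n\lg n)$
  bits suffice to answer emptiness and approximate counting queries
  in $O(\lg\lg n)$ time, with failure probability $\lg^{-c}n$ for any
  constant~$c$. With $(1+\eps)n\lg n$ bits, the $k$ points in a
  rectangle can be counted exactly in $O(\lg\lg n+\lg k/\lg\lg n)$
  time. The first term is known to be necessary. We prove in the cell
  probe model that the second is necessary too, even with
  $n\lg^{O(1)}n$ space and failure probability $1/3$.
\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ points in the plane, let $R$ be an
axis-aligned rectangle, and let $k=|P\cap R|$. A \emph{range
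emptiness} query asks whether $k=0$, a \emph{range counting} query
asks for $k$, and an \emph{approximate range counting} query with
accuracy $\gamma$ asks for an integer within $\gamma k$ of $k$. We
study static data structures for these queries on a unit cost RAM
with words of $\Theta(\lg n)$ bits. The points are in \emph{rank
space}: each row and each column of the grid $[n]\times[n]$ holds
exactly one of them, where $[n]=\{0,\dots,n-1\}$.

Optimal space and optimal query time have each been achieved for
emptiness, approximate counting and output-sensitive counting, but
not by the same data structure. Our main result achieves both at once
for all three problems. The data structure is \emph{Monte Carlo}: it
draws a random hash function during preprocessing, and for every
fixed input and query it is correct except with a small probability.

\subsection{Previous Work}

Throughout, $\eps>0$ is an arbitrarily small constant.
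P\v{a}tra\c{s}cu and Thorup~\cite{PT06,PT07} proved that range
emptiness in $n\lg^{O(1)}n$ space requires $\Omega(\lg\lg n)$ time,
even in rank space and with constant error probability. Alstrup,
Brodal and Rauhe~\cite{ABR00} attained this time with
$O(n\lg^\eps n)$ words, and Chan, Larsen and
P\v{a}tra\c{s}cu~\cite{CLP11} with $O(n\lg\lg n)$ words. In linear
space, the $O(\lg n)$ time of Chazelle~\cite{Cha88} was eventually
lowered to $O(\lg^\eps n)$~\cite{CLP11}. To our knowledge neither
bound of~\cite{CLP11} has been improved since, with or without
randomization.

Range counting takes $O(\lg n/\lg\lg n)$ time with $O(n)$
words~\cite{JMS04}, and even with $n\lg n+o(n\lg n)$
bits~\cite{BHMM09}. This time is optimal in the worst
case~\cite{Pat07,Pat11}. Brodal and Larsen~\cite{BL14} obtained the
same tight time bound, in linear space, for counting the maximal
points in a rectangle. Small or approximate counts can be found
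faster. Chan and Wilkinson~\cite{CW13} count exactly in
$O(\lg\lg n+\lg k/\lg\lg n)$ time, and with constant accuracy in
$O(\lg\lg n)$ time, in both cases using $O(n\lg\lg n)$ words.
Table~\ref{tab:results} lists these bounds.

\begin{table}[t]
  \centering
  \caption{Bounds for points in rank space. The new data structures
    are Monte Carlo; the earlier ones never err.}
  \label{tab:results}
  \vspace{2ex}
  \begin{tabular}{lccl}
    Query & Space & Query time & Reference \\
    \hline
    Emptiness & $O(n\lg^\eps n)$ words & $\lg\lg n$ & \cite{ABR00} \\
     & $O(n\lg\lg n)$ words & $\lg\lg n$ & \cite{CLP11} \\
     & $O(n)$ words & $\lg^\eps n$ & \cite{CLP11} \\
     & $(1+o(1))\,n\lg n$ bits & $\lg n/\lg\lg n$ & \cite{BHMM09} \\
     & $(1+o(1))\,n\lg n$ bits & $\lg\lg n$ & \textbf{New} \\
    \hline
    Approximate counting & $O(n\lg\lg n)$ words & $\lg\lg n$ & \cite{CW13} \\
     & $(1+o(1))\,n\lg n$ bits & $\lg\lg n$ & \textbf{New} \\
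    \hline
    Exact counting & $(1+o(1))\,n\lg n$ bits & $\lg n/\lg\lg n$ & \cite{BHMM09} \\
     & $O(n\lg\lg n)$ words & $\lg\lg n+\lg k/\lg\lg n$ & \cite{CW13} \\
     & $(1+\eps)\,n\lg n$ bits & $\lg\lg n+\lg k/\lg\lg n$ & \textbf{New} \\
    \hline
  \end{tabular}
\end{table}

\paragraph{Ball Inheritance.}

The tradeoffs in~\cite{CLP11,CW13}, and those for skyline reporting
in~\cite{BL14}, have a common source. A compressed range tree
identifies a point only by its position in the list of some node.
Recovering its coordinates is the \emph{ball-inheritance}
problem~\cite{CLP11}. The best solutions take $O(\lg^\eps n)$ time in
linear space, or $O(\lg\lg n)$ time in $O(n\lg\lg n)$ space.
Gr{\o}nlund and Larsen~\cite{GL16} proved that the known tradeoff for
ball inheritance is tight for larger space, and conjectured that it
is tight down to linear space.

The closest precedent for avoiding this cost comes from text
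indexing. Thankachan~\cite{Tha26} and Kempa and
Kociumaka~\cite{KK26} recently showed that inverse suffix arrays
escape the analogous tradeoff for suffix arrays. There the string to
be located can be read in full and is guaranteed to occur, so a
monotone minimal perfect hash function~\cite{BBPV09} can stand in for
a long pointer. A range query comes with no such guarantee.

\subsection{Our Results}

In Section~\ref{sec:upper} we give a data structure of
$n\lg n+O(n\lg n/\lg\lg n)$ bits that answers emptiness queries in
$O(\lg\lg n)$ worst case time and fails with probability at most
$\lg^{-c}n$, for any constant $c$. In the same time it counts with
accuracy $\lg^{-c}n$. The time is optimal, and the space is optimal
up to lower order terms. With $(1+\eps)n\lg n$ bits, the same
construction accepts any accuracy $\gamma\ge0$ as part of the query
and takes time
\[
O\left(\lg\lg n+\frac{\lg\min\{k+2,1/\gamma\}}{\lg\lg n}\right),
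\]
with failure probability $2^{-\Omega((\lg\lg n)^2)}$. Exact counting
is the case $\gamma=0$. In Section~\ref{sec:lower} we show that no
Monte Carlo data structure of size $n\lg^{O(1)}n$ improves on this
time.

Section~\ref{sec:error} treats smaller failure probabilities. With
$O(n)$ words and failure probability $\delta$, an emptiness query
takes $O(\lg\lg n+\lg^\eps(1/\delta))$ time. For $\delta=1/n$ this is
the time bound of~\cite{CLP11}. Our errors are two-sided, and it
remains open whether linear space and $O(\lg\lg n)$ time are possible
without errors. We also do not reduce the time per point in range
reporting.

The upper bounds do not solve ball inheritance faster. They rest on
the fact that these queries only need to \emph{compare} a stored
point with a query coordinate. In~\cite{CLP11}, a pointer that skips
$\ell$ levels of the range tree costs $\Theta(\ell)$ bits, because it
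spells out $\ell$ bits of the point. Each of the $\lg\lg n$ pointer
lengths therefore takes linear space. In a comparison, a pointer is
worth following only if the skipped bits equal those of the query. In
that case the query can supply them, and a short fingerprint tells us
whether we are in that case. The cost of a pointer becomes
independent of its length, and the total space becomes a geometric
sum. Binary search with fingerprints is the classical way to compare
two integers in communication complexity; see~\cite{Nis93}. What we
add is a way to run it from any level of the range tree, on either
coordinate, within $o(\lg n)$ extra bits per point.

\subsection{Preliminaries}

\paragraph{Coordinates.}
Points on a larger grid $[U]\times[U]$, with coordinates that fit in
a word, reduce to rank space at the cost of $O(n)$ words and four
predecessor searches per query, each taking $O(\lg\lg U)$
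time~\cite{Wil83}. Logarithms are binary, and $n$ is assumed to
exceed a sufficiently large constant. For bit strings $z$ and $z'$,
$\lcp(z,z')$ is the length of their longest common prefix. For
strings of $O(\lg n)$ bits it is computed in $O(1)$ time by table
lookup.

\paragraph{Basic Data Structures.}
We use the following standard results. All query times are worst
case.

\begin{lemma}[\cite{Jac89,CM96,RRR07}]
\label{lem:bits}
  A bit vector of length $m$ can be stored in $O(m)$ bits with $O(1)$
  time rank and select queries. An increasing sequence of $m$
  integers from $[U]$ can be stored in $O(m(1+\lg(U/m)))$ bits with
  $O(1)$ time access to any element.
\end{lemma}

\begin{lemma}[\cite{FKS84,Wil83}]
\label{lem:dict}
  A set of $m$ keys of $O(\lg n)$ bits, each with $O(1)$ words of
  associated data, can be stored in $O(m+1)$ words with $O(1)$ time
  lookups and $O(\lg\lg n)$ time predecessor and successor searches.
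\end{lemma}

\begin{lemma}[\cite{DHKP97}]
\label{lem:hash}
  For $1\le b\le u=O(\lg n)$ there is a random function
  $\varphi:\{0,1\}^u\to\{0,1\}^b$, stored in $O(1)$ words and
  evaluated in $O(1)$ time, such that
  $\Pr[\varphi(z)=\varphi(z')]\le2^{1-b}$ for all $z\ne z'$.
\end{lemma}

\section{Lower Bound}
\label{sec:lower}

We begin with the space. The point in a given column is found by
binary search with $\ceil{\lg n}$ emptiness queries. If a query fails
with probability at most $\lg^{-2}n$, the search fails with
probability $O(1/\lg n)$. For a uniformly random input, Fano's
inequality then leaves $O(1)$ bits of entropy in each point given the
memory. Hence the memory has at least $\lg(n!)-O(n)=n\lg n-O(n)$
bits.

The term $\lg\lg n$ in the query time is necessary
by~\cite{PT07}. This holds already for $k=0$, since a time bound for
empty rectangles yields an emptiness test by stopping any query that
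runs longer. The rest of this section concerns the other term. We
work in the cell probe model, where the memory consists of $S$ cells
of $w$ bits and a query is charged only for the cells it reads.

\begin{theorem}
\label{thm:lower}
  Let $2\le K\le n$, $w=\lg^{O(1)}n$ and $S=n\lg^{O(1)}n$. Suppose
  that for every rectangle containing fewer than $K$ points, a
  randomized data structure returns the number of points within $t$
  probes with probability at least $2/3$. Then
  $t=\Omega(\lg K/\lg\lg n)$.
\end{theorem}

An answer with accuracy $\gamma$ is exact when $k<1/\gamma$, so the
theorem also covers approximate counting. The butterfly graph, its
view as a set of rectangles, and the simulation of many queries in
parallel are taken from~\cite{PT06,Pat11}; see also~\cite{BL14}. The
reduction in~\cite{Pat11} needs all the parallel queries to be
correct. We use a rank argument in the spirit of~\cite{Pat07}
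instead, which allows a third of them to be wrong.

We may assume $S\ge n$ and $t\le\lg n$, and we stop every query after
$t$ probes. Let $D$ be the least power of~$4$ with
$\sqrt D\ge480\,w\lg n$, so $\lg D=\Theta(\lg\lg n)$. If $K<D^4$, the
theorem only asserts $t=\Omega(1)$, which is clear. Otherwise let
$\ell\ge1$ be the largest integer with $8\ell D^{\ell+1}\le K$. Then
$\ell\lg D=\Omega(\lg K)$.

\paragraph{Parities in the Butterfly Graph.}

A butterfly has layers $0,\dots,\ell$, each with $D^\ell$ nodes. Its
source-to-sink \emph{paths} are the pairs $(x,y)\in[D^\ell]^2$,
written with $\ell$ digits in base $D$. The node of $(x,y)$ on layer
$i$ is named by the first $\ell-i$ digits of $x$ and the first $i$
digits of $y$. Its edge to layer $i+1$ is named by these digits
together with the next digit of $y$. There are $E=\ell D^{\ell+1}$
edges, and those between two consecutive layers form disjoint copies
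of $K_{D,D}$. The paths through any one edge form a rectangle
$[x_1,x_2)\times[y_1,y_2)$.

Take $\floor{n/(8E)}\ge1$ disjoint butterflies, and let
$N\ge n/(16\ell D)$ be their total number of sources. An input $Z$
assigns a bit to every edge. For a path $q$, let $Z(q)$ be the parity
of the bits on its edges.

\paragraph{From Parities to Counts.}

Each butterfly gets its own $8E\times8E$ square on the diagonal of
the grid, and the rest of the diagonal is filled with dummy points.
The rectangles of a butterfly have $4E$ corners, counted with
multiplicity. Give each corner a \emph{main} column among the first
$4E$ columns of the square, in order of $x$-coordinate, and a main
row among the first $4E$ rows, in order of $y$-coordinate. Give it
also a \emph{spare} column and a spare row among the remaining ones.
If the corner belongs to an edge with bit $1$, create the points
(main, main) and (spare, spare). Otherwise create (main, spare) and
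(spare, main). The result is a point set in rank space.

For a path $q=(x,y)$, query the rectangle formed by the main columns
of the corners with $x$-coordinate at most $x$ and the main rows of
the corners with $y$-coordinate at most $y$. This rectangle does not
depend on $Z$ and contains at most $4E<K$ points. An edge with bit
$0$ contributes no point to it. An edge with bit $1$ contributes
$|\{i:x_i\le x\}|\cdot|\{i:y_i\le y\}|$ points, which is odd exactly
when $q$ uses the edge. Hence the parity of the count is $Z(q)$.

\paragraph{Parallel Queries.}

Bob receives a uniformly random $Z$ and builds the data structure.
Alice independently receives a uniformly random perfect matching in
every $K_{D,D}$. Her matchings form a set $Q$ of $N$ paths that visit
every node once, and
\[
H(Q)=\ell\,(N/D)\lg(D!)\ge\ell N(\lg D-2)\;.
\]
Fix the random bits of the data structure so that the expected number
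of paths in $Q$ receiving the wrong parity is at most $N/3$. The
players run the $N$ queries in $t$ rounds. In each round Alice names
a set of $N$ cells that includes those the queries want to read, and
Bob returns their contents. Let $\Pi$ be the transcript. Since $Q$
and $Z$ are independent,
\begin{equation}
\label{eq:info}
I(Q;\Pi)\le H(\Pi\mid Z)\le t\lg\binom SN=O(tN\lg\lg n)\;,\qquad
I(Z;\Pi)\le H(\Pi\mid Q)\le tNw\;.
\end{equation}
The protocol is deterministic, so $Q$ and $Z$ remain independent
given $\Pi$.

Call a path $q$ \emph{biased} for a transcript $\pi$ if, given
$\Pi=\pi$, one value of $Z(q)$ has probability at least $3/5$. Let
$r(\pi)$ be the rank over $\mathbb F_2$ of the edge incidence vectors
of all biased paths.

\begin{lemma}
\label{lem:biased}
  The expected number of biased paths in $Q$ is at least $N/6$, and
  $\mathbb E[r(\Pi)]\le40\,tNw$.
\end{lemma}

\begin{proof}
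Alice's answers are determined by $(Q,\Pi)$, and the distribution of
$Z$ given $(Q,\Pi)$ depends only on $\Pi$. Thus the parity she
obtains for an unbiased path is wrong with conditional probability
more than $2/5$. The expected number of unbiased paths in $Q$ is
therefore at most $(N/3)/(2/5)=5N/6$.

For the second claim, extend $r(\pi)$ linearly independent biased
paths to a basis of the edge space. The inner products of $Z$ with
the basis vectors determine $Z$. The binary entropy of $2/5$ is below
$1-1/40$, so subadditivity gives $H(Z\mid\Pi=\pi)\le H(Z)-r(\pi)/40$.
Now average over $\pi$ and apply~(\ref{eq:info}).
\end{proof}

\paragraph{Deriving the Lower Bound.}

Given $\pi$, mark every edge that lies on some biased path. A path
has exactly one edge leaving layer $i$, so paths with distinct edges
leaving layer $i$ are linearly independent. Hence at most $r(\pi)$
marked edges leave each layer. Call a node \emph{wide} if more than
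$\sqrt D$ marked edges leave it. There are at most
$\ell\,r(\pi)/\sqrt D$ wide nodes. Call a non-sink node \emph{cheap}
if it is not wide and its path in $Q$ is biased. By
Lemma~\ref{lem:biased}, the expected number of cheap nodes is at
least
\[
\ell N/6-40\,\ell\,tNw/\sqrt D\ \ge\ \ell N/12\;.
\]

We can encode $Q$ given $\Pi$ by going through the $\ell N$ non-sink
nodes. For each we write one bit saying whether it is cheap, followed
by its outgoing edge in $Q$. The edge takes $\frac12\lg D$ bits at a
cheap node and $\lg D$ bits elsewhere. Therefore
$H(Q\mid\Pi)\le\ell N(1+\frac{23}{24}\lg D)$, and
\[
I(Q;\Pi)\ \ge\ \ell N\left(\tfrac1{24}\lg D-3\right)\ =\ \Omega(N\lg K)\;.
\]
Comparing with~(\ref{eq:info}) gives $t=\Omega(\lg K/\lg\lg n)$,
which proves Theorem~\ref{thm:lower}.

\section{Emptiness and Counting Data Structure}
\label{sec:upper}

This section proves our main result.

\begin{theorem}
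\label{thm:main}
  Let $1/\lg\lg n\le\eta\le1$. A set $P$ of $n$ points in rank space
  can be stored in $n\lg n+O(\eta\,n\lg n)$ bits so that the following
  holds for every rectangle $R$ and every $\gamma\in[0,1/2]$, where
  $k=|P\cap R|$. With probability at least $1-2^{-\eta(\lg\lg n)^2}$,
  the query $(R,\gamma)$ returns an integer between $(1-\gamma)k$
  and $k$ in time
  \[
  O\left(\lg\lg n+\frac{\lg\min\{k+2,1/\gamma\}}{\eta\lg\lg n}\right).
  \]
  For $\gamma=1/2$, which decides emptiness, the time is always
  $O(\lg\lg n)$.
\end{theorem}

The bounds in the introduction follow by taking $\eta=c/\lg\lg n$, or
by taking $\eta$ to be a small constant.

The points are stored once, in a compressed range tree, and all other
components together take $O(\eta\,n\lg n)$ bits. The central
component compares a point, known only by its position in the tree,
with a given coordinate. A constant number of comparisons locate a
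coordinate in a sorted list whose keys are not stored. This lets us
count exactly within short pieces of the lists of the tree. Longer
pieces are reduced to short ones by tables that are sparse enough to
be stored explicitly. We first describe these components and then the
query algorithm.

\paragraph{The Base Tree.}

Let $d=\floor{\frac14\lg\lg n}$ and $\Delta=2^d$, and let $h$ be the
least multiple of $d$ with $2^h>n$. Thus $2^h\le\Delta n$.
Coordinates and positions are written with $h$ bits, most significant
first. The \emph{levels} of the base tree are the numbers
$0,d,2d,\dots,h$. A node $v$ on level $a$ is a string of $a$ bits,
and its $\Delta$ children extend it by $d$ bits. Its \emph{slab}
$I_v$ is the interval of all $h$-bit numbers with prefix $v$. A point
$p=(p.x,p.y)$ belongs to $v$ if $p.x\in I_v$.

Let $L_a[0..n-1]$ list $P$ sorted by node on level $a$, and by
$y$-coordinate within each node. Let $\pos_a(p)$ be the position of
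$p$ in $L_a$. As $P$ is in rank space, the points of $v$ occupy
exactly the positions $I_v\cap[n]$. Consequently,
\begin{equation}
\label{eq:pos}
\pos_0(p)=p.y\;,\quad\text{and $\pos_a(p)$ and $p.x$ have the same first $a$ bits.}
\end{equation}
A \emph{run} is a set of points of one node that are consecutive in
$L_a$. It is specified by the node and an interval of positions. The
points of a run that belong to a given descendant form a run of that
descendant.

The lists $L_a$ are not stored. We use the following representation,
which is a multiary wavelet tree~\cite{FMMN07,BHMM09}.

\begin{lemma}
\label{lem:tree}
  For each level $a<h$, a structure of $nd+O(n)$ bits supports the
  following in $O(1)$ time.
  \begin{enumerate}
  \item Convert $\pos_a(p)$ to $\pos_{a+d}(p)$, or conversely.
  \item Given a run $C$ of a node on level $a$ and a child $u$ of that
    node, return the run formed by the points of $C$ in $u$, and the
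    number of points of $C$ to the left of $I_u$.
  \end{enumerate}
\end{lemma}

\begin{proof}
Store the packed array $A$, where $A[i]\in[\Delta]$ consists of bits
$a+1,\dots,a+d$ of $L_a[i].x$. Cut it into chunks of $\Delta^2$
entries, so that a chunk has $o(\lg n)$ bits. For every chunk and
every $\sigma\le\Delta$, record the number of entries before the chunk
that are smaller than $\sigma$. These counts are stored in full for
every $h$'th chunk. For the other chunks they are stored in $O(\lg h)$
bits each, relative to the last full count. This takes $O(n)$ bits.
Using one table lookup on a chunk, we can then count the entries
smaller than or equal to any given value in any interval of $A$.

To find the $j$'th occurrence of a value, write the number of
occurrences of each value in each chunk in unary, ordered by value
and then by chunk. This bit vector has length $O(n)$. A select query
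on it gives the right chunk, and the counts and a table lookup give
the position in the chunk.

If $u$ is child number $\sigma$ of $v$, then the $j$'th point of $u$
corresponds to the $j$'th occurrence of $\sigma$ among the positions
of $v$. Both operations thus reduce to $O(1)$ of the queries above.
\end{proof}

The base tree takes $nh+O(nh/d)=n\lg n+O(n\lg n/\lg\lg n)$ bits. By
repeating the first operation we can \emph{follow} a point from level
$a$ to level $a'$ in $O(1+|a-a'|/d)$ time. By repeating the second we
can, in the same time, \emph{descend} from a run $C$ towards a
coordinate $x$ in its slab. This yields the part of $C$ in the node on
level $a'$ whose slab contains $x$, and the number of points of $C$ to
the left of that slab.

\paragraph{Boxes.}

For a level $a$, an integer $0\le j\le h$ and $q\in[2^h]^2$, let
$\Rect_{a,j}(q)$ be the rectangle of all points in $[2^h]^2$ that agree
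with $q$ on the first $a$ bits of the $x$-coordinate and the first $j$
bits of the $y$-coordinate. For $p\in P$ define
\[
j_a(p)=\min\{\,j:|P\cap\Rect_{a,j}(p)|\le h^2\,\}\;,\qquad
\Bx_a(p)=\Rect_{a,j_a(p)}(p)\;.
\]
Increasing $a$ shrinks $\Rect_{a,j}(p)$, so
\begin{equation}
\label{eq:mono}
a\le a'\quad\text{implies}\quad j_a(p)\ge j_{a'}(p)\;.
\end{equation}
If $p'\in P\cap\Bx_a(p)$, then $\Rect_{a,j}(p')=\Rect_{a,j}(p)$ for all
$j\le j_a(p)$, and hence $\Bx_a(p')=\Bx_a(p)$. The boxes of level $a$
therefore partition $L_a$ into runs of at most $h^2$ points. The
\emph{offset} of $p$ on level $a$ is its index within its box. It takes
$O(\lg h)$ bits.

\begin{lemma}
\label{lem:box}
  For any level $a$, a structure of $O(n\lg h)$ bits returns
  $\Bx_a(p)$ given $\pos_a(p)$, and returns the first position of a
  given box of level $a$, both in $O(1)$ time.
\end{lemma}

\begin{proof}
Store $j_a(p)$ at position $\pos_a(p)$ of an array. A box with $j=0$
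contains all the points of a node, so for these boxes both operations
follow from the layout of $L_a$. A box with $j\ge1$ is one half of a
rectangle $\Rect_{a,j-1}$ that contains more than $h^2$ points. For each
$j$ there are fewer than $n/h^2$ such rectangles, so there are at most
$2n/h$ such boxes in total. We store them explicitly, both in an array
sorted by position and in a dictionary that returns their first
positions. This takes $O(n)$ bits. A bit vector marks these first
positions, and a rank query on it gives the array index of the box
containing a position.
\end{proof}

\paragraph{Comparing Without Decoding.}

A \emph{comparison} is one of the following two operations, where $a$
is any level and $p=L_a[i]$.

\begin{description}
\item[$\LcpX(a,i,x)$] Returns $\lcp(x,p.x)$.
\item[$\LcpY(a,i,y)$] Returns $\lcp(y,p.y)$.
\end{description}

Draw $\varphi:\{0,1\}^{2h}\to\{0,1\}^b$ from Lemma~\ref{lem:hash}. The
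\emph{fingerprint} of a rectangle is the value of $\varphi$ on its lower
left corner. A \emph{test} checks whether two rectangles of the same
dimensions have the same fingerprint. It is a \emph{false match} if they
do although the rectangles differ. False matches are our only source of
error. Until the end of Section~\ref{sec:query}, all claims about
correctness and time assume that none occurs.

\begin{lemma}
\label{lem:compare}
  Let $s\le h$ be a positive multiple of $d$, and let
  $\lg h\le b\le2h$. Suppose that a point can be followed from level $a$
  to level $a'$ in time $\tau$ whenever $|a-a'|\le s$. Then with
  $O(nbh/s)$ additional bits, a comparison takes $O(\lg h+\tau)$ time
  and $O(\lg h)$ tests.
\end{lemma}

\begin{proof}
Let $m=\floor{h/s}$. For $0\le e\le m$, call level $es$ \emph{station}
number $e$, and store Lemma~\ref{lem:box} for it. Two stations are
\emph{linked} if, for some $r\ge0$, their numbers are consecutive
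multiples of $2^r$. There are at most $\sum_r m/2^r\le2m$ linked pairs.
For every ordered pair of linked levels $(a,a')$ we store an array whose
entry $\pos_a(p)$ holds
\[
j_{a'}(p)\;,\qquad\text{the offset of $p$ on level $a'$}\;,\qquad
\text{the fingerprint of $\Bx_{a'}(p)$}\;.
\]
An entry has $O(b)$ bits regardless of $|a-a'|$, so the total space is
$O(nbm)$ bits.

\emph{Using a link.} Let $q\in[2^h]^2$. Call a station on level $a'$
\emph{good} if $q\in\Bx_{a'}(p)$. Suppose that we know $\pos_a(p)$ and
that $a$ is linked to $a'$. We read $j=j_{a'}(p)$ and test the
fingerprint of $\Rect_{a',j}(q)$ against the stored one. The station is
good exactly when $\Rect_{a',j}(q)=\Bx_{a'}(p)$, so the test decides
whether it is good. If it is, we have obtained $\Bx_{a'}(p)$ explicitly
from the bits of $q$. Its first position plus the stored offset is
$\pos_{a'}(p)$. All of this takes $O(1)$ time.

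\emph{Searching.} Suppose that we start at a good station and that, in a
chosen direction, the stations are good up to some number $e^*$ and bad
beyond it. Numbers outside $[0,m]$ count as bad and need no test. We find
$e^*$, and the position of $p$ there, in two phases. Below, $\pm$ denotes
the chosen direction.

In the first phase, at station $e$, let $2^r$ be the largest power of two
dividing $e$. For $e=0$ let it be the least power of two exceeding $m$. If
$e\pm2^r$ is good, move there and repeat. Every move increases $r$, so
after $O(\lg h)$ moves $e\pm2^r$ is bad. In the second phase, for
$r'=r-1,\dots,0$, move from the current station $e$ to $e\pm2^{r'}$ if that
station is good. Before step $r'$, station $e$ is good, $2^{r'+1}$ divides
$e$, and $e\pm2^{r'+1}$ is bad. Hence the required link exists whenever
$e\pm2^{r'}\in[0,m]$, and either outcome preserves the invariant. At the end
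$e$ is good and $e\pm1$ is bad, so $e=e^*$.

Both comparisons begin by following $p$ to the nearest station $a_0\le a$
and looking up $\Bx_{a_0}(p)$. Let $(x_0,y_0)$ be its lower left corner. This
reveals the first $a_0$ bits of $p.x$ and the first $j_{a_0}(p)$ bits of
$p.y$. If the given coordinate disagrees with the revealed bits, we know the
answer. Assume that it agrees with them.

\emph{The $x$-coordinate.} Let $q=(x,y_0)$ and consider stations
$a'\ge a_0$. By~(\ref{eq:mono}), $y_0$ agrees with $p.y$ on the first
$j_{a'}(p)$ bits. So $a'$ is good if and only if $a'\le\lcp(x,p.x)$. Search
towards the leaves for the last good level $a^*$, and follow $p$ from there
to level $a''=\min\{a^*+s,h\}$. By~(\ref{eq:pos}) we learn the first $a''$
bits of $p.x$. Either these are all its bits, or $a''$ is a bad station and
they include the first bit that differs from $x$.

\emph{The $y$-coordinate.} Let $q=(x_0,y)$ and consider stations
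$a'\le a_0$. Now $x_0$ agrees with $p.x$ on the first $a'$ bits. So $a'$ is
good if and only if $j_{a'}(p)\le\lcp(y,p.y)$, and by~(\ref{eq:mono}) this
condition is monotone in $a'$. Search towards the root for the last good
level $a^*$. If $a^*=0$, we have found $\pos_0(p)=p.y$. Otherwise follow $p$
to the bad station $a^*-s$ and look up its box. This reveals the first
$j_{a^*-s}(p)>\lcp(y,p.y)$ bits of $p.y$, which include the first bit that
differs from $y$.
\end{proof}

We now fix the parameters. Let $g$ be the least multiple of $d$ with
$g\ge(\lg\lg n)^2$, and let $\lambda=\ceil{\eta(\lg\lg n)^2}$. Then
$\lg h=O(\lambda)$ and $\lambda/g=O(\eta)$. We apply
Lemma~\ref{lem:compare} with
\[
s=g\;,\qquad b=\lambda+2\ceil{\lg h}\;,\qquad\tau=O(g/d)=O(\lg\lg n)\;.
\]
It uses $O(\eta\,n\lg n)$ bits, and a comparison takes $O(\lg\lg n)$ time.

\paragraph{From Comparisons to Ranks.}

The next lemma is the blind search of~\cite{AFK84,FG99,GORR09}. It is
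usually stated with access to the keys. We include the proof because we
only have access to their common prefixes with the query.

\begin{lemma}
\label{lem:blind}
  For keys $z_0<\dots<z_{n-1}$ of $2h$ bits there is an index of
  $O(n\lg h)$ bits that finds the number of keys smaller than a given
  $z$ in $O(\lg h)$ time, plus four calls to an oracle that maps $j$ to
  $\lcp(z_j,z)$.
\end{lemma}

\begin{proof}
Let $f=\ceil{h^{1/4}}$. The keys whose indices are multiples of $f^4$ are
stored explicitly by Lemma~\ref{lem:dict}, in $O(n)$ bits. If $z\le z_0$, the
answer is $0$. Otherwise a predecessor search gives the largest multiple $j$
of $f^4$ with $z_j<z$. For $e=3,2,1,0$ we locate $z$ in the group
$\{z_{j+if^e}:0\le i<f,\ j+if^e<n\}$, and replace $j$ by the index of the
largest key of the group that is smaller than $z$. The answer is the final
value of $j+1$. For each $e$, the groups that can arise are disjoint.

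For each group we store its compacted binary trie without edge labels, that
is, its shape and the string depth of each node. This takes
$O(f\lg h)=o(\lg n)$ bits per group and $O(n\lg h)$ bits in total. To locate
$z$, descend from the root, branching on bit $i+1$ of $z$ at a node of string
depth $i$. Let $z^*$ be the key reached, and obtain $\mu=\lcp(z^*,z)$ from
the oracle. If $\mu=2h$, then $z=z^*$. Otherwise the path has no branching
node of depth $\mu$, since $z^*$ would then agree with $z$ on bit $\mu+1$.
The keys that share their first $\mu$ bits with $z$ are thus the leaves below
the first node on the path of depth greater than $\mu$. In sorted order, $z$
comes immediately before them if its bit $\mu+1$ is $0$, and immediately
after them otherwise.

This last step is a table lookup on the trie, the leaf, $\mu$ and one bit.
For the descent, cut $z$ into $O(1)$ pieces of at most $\frac12\lg n$ bits. A
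table indexed by a trie, a node, a piece and the number of the piece performs
all the branchings that depend on that piece. Both tables have $n^{1/2+o(1)}$
bits, and a group is handled in $O(1)$ time.
\end{proof}

The multiples of $g$ smaller than $h$ are called \emph{checkpoints}. There
are $O(h/g)$ of them, so we can afford $O(n\lambda)$ bits for each. For a run
$C$, let $\Left(C,x)$ be the number of its points with $x$-coordinate smaller
than $x$. This is $0$ or $|C|$ if $x$ is outside the slab of $C$, so in
computing it we assume that $x$ is inside. For $c\ge0$ define
\[
\gamma_c=2^{-\lambda2^c}\;,\qquad M_c=h^6/\gamma_c\;.
\]
The \emph{class} of a run $C$ is the least $c$ with $|C|\le M_c$. Let
$c_{\max}$ be the least $c$ with $\lambda2^c\ge h$. Then $2^{c_{\max}}\le h$
and $\gamma_{c_{\max}}<1/n$, and every run has class at most $c_{\max}$.

\begin{lemma}
\label{lem:short}
  With $O(n\lambda)$ bits per checkpoint, each of the following takes
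  $O(\lg\lg n)$ time plus $O(1)$ comparisons.
  \begin{enumerate}
  \item Given a non-empty node $v$ on a checkpoint and $y_1\le y_2$, find
    the run of the points of $v$ with $y$-coordinate in $[y_1,y_2)$.
  \item Given a run $C$ of class $0$ on any level, compute $\Left(C,x)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ be a checkpoint. For the first operation, the key of a point is the
name of its node on level $a$, padded with zeros to $h$ bits, followed by its
$y$-coordinate. The list $L_a$ is sorted by these keys, and we index them by
Lemma~\ref{lem:blind}. The ranks of the keys $(v,y_1)$ and $(v,y_2)$ delimit
the run. To answer an oracle call for index $j$ and key $(v,y)$, read the
node of $L_a[j]$ from $j$. If it is not $v$, the answer is immediate.
Otherwise it is $h+\LcpY(a,j,y)$.

For the second operation, let $B$ be the least power of $\Delta$ with
$B\ge M_0$. Then $\lg B=O(\lambda)$, and in particular $\lg B<h$. Cut $L_a$
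into \emph{blocks} of $B$ positions, ignoring node boundaries. Let $\rho(i)$
be $B\floor{i/B}$ plus the number of points in the block of $i$ that are to
the left of $L_a[i]$. The set $P_a=\{(\rho(i),i):i\in[n]\}$ is in rank space.
In its base tree the non-empty nodes on level $h-\lg B$ are the blocks, and
$(\rho(i),i)$ has position $i$ on that level. We store this tree from level
$h-\lg B$ downwards, which takes $O(n\lg B)=O(n\lambda)$ bits. Following a
point up from leaf $j$ computes $\rho^{-1}(j)$ in
$O(\lg B/d)=O(\lg\lg n)$ time.

Give $L_a[i]$ a second key, consisting of $\floor{i/B}$ written with $h$ bits
followed by $L_a[i].x$, and index these keys by Lemma~\ref{lem:blind}. The
key of rank $j$ belongs to position $\rho^{-1}(j)$ in block $\floor{j/B}$. An
oracle call is thus immediate if the block numbers differ, and otherwise its
answer is $h+\LcpX(a,\rho^{-1}(j),x)$. Given a block and a coordinate $x$, we
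obtain the rank $r$ of their combined key. For $i$ in the block,
$L_a[i].x<x$ holds if and only if $\rho(i)<r$. To count such $i$ in an
interval of the block, we descend from that interval towards $r$ in the tree
of $P_a$, down to the leaves. If $r$ lies beyond the slab of the block, the
whole interval is counted instead.

Finally, given a run $C$ of class $0$, descend towards $x$ until reaching a
checkpoint or level $h$. This takes $O(g/d)$ time and counts the points of
$C$ that branch off to the left. On level $h$ nothing remains to be counted.
On a checkpoint the remaining run has at most $B$ points, so it meets at most
two blocks, and we count in each as above.
\end{proof}

\paragraph{Long Runs.}

Longer runs are handled by the grid recursion of Alstrup, Brodal and
Rauhe~\cite{ABR00}. We choose the columns of the grid so that every
subproblem is again a run of the base tree. The recursion then needs no copies
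of the points.

\begin{lemma}
\label{lem:grid}
  For a run $C$ of class $c\ge1$ there is a structure of $O(|C|/h^2)$ bits
  that computes $\Left(C',x)$, for any run $C'\subseteq C$ of the same node,
  in $O(2^c\lg\lg n)$ time plus $O(2^c)$ comparisons.
\end{lemma}

\begin{proof}
Let $v$ be the node of $C$, $m=|C|$ and $M=M_{c-1}$, so $M<m\le M_c$. Cut $C$
into $\ceil{m/M}$ \emph{rows} of $M$ consecutive points, the last possibly
shorter. Call a node in the subtree of $v$ \emph{heavy} if more than $M$
points of $C$ belong to it. Then $v$ is heavy, no leaf is heavy, and each
level has fewer than $m/M$ heavy nodes. For each non-heavy child $u$ of a
heavy node, the points of $C$ in $u$ form a \emph{column}, which may be empty.
The slabs of the columns partition $I_v$, and there are at most
$\Delta(h/d)\,m/M\le h^2m/M$ columns. Every row and every column is a run of
class at most $c-1$.

We store the node and positions of each row and column, and a predecessor
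structure on the slabs of the columns. For every $r$ and every column $u$, we
store how many points of the first $r$ rows lie to the left of $I_u$, and how
many lie in $I_u$. As $M_c/M^2=h^{-6}$, this takes
$O(h^2m^2/M^2)=O(m/h^4)$ words, or $O(m/h^3)$ bits. We recurse on the rows and
columns of positive class and keep pointers to their structures. The rows
partition $C$, and so do the columns. Hence the runs at recursion depth $e<c$
have total size at most $2^em$, and the total space is
$O(2^cm/h^3)=O(m/h^2)$ bits.

By subtraction it suffices to treat the case where $C'$ is a prefix of $C$.
Such a prefix consists of the first $r$ rows, for some $r$, and a prefix of
the next row. Find the column $u$ with $x\in I_u$. The points of the first $r$
rows that lie to the left of $I_u$ are counted by the table. Those in $I_u$
form a prefix of the column, whose length is in the table. We recurse on this
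prefix and on the prefix of the next row, and use Lemma~\ref{lem:short} for
runs of class $0$. The recursion is binary and has depth at most $c$.
\end{proof}

\paragraph{Segments and Spans.}

For every checkpoint, every $c\le c_{\max}$ and every node $v$ on the
checkpoint, cut the points of $v$ into runs of $M_c$ points, the last possibly
shorter. These are the \emph{$c$-segments} of $v$, and those with exactly
$M_c$ points are \emph{full}. Every segment of positive class gets the
structure of Lemma~\ref{lem:grid}.

Number the $c$-segments of $v$ from $0$. A \emph{span} is a union of full
segments whose numbers form a prefix or a suffix of a dyadic interval
$[i2^e,(i+1)2^e)$. Any sequence of consecutive full segments is the disjoint
union of at most two spans. They are found in $O(1)$ time by splitting at the
most significant bit in which the first and last numbers differ. A span is
determined by $e$, one of its end segments, and whether it is a prefix or a
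suffix. So there are $O(hn/M_c)$ spans for each checkpoint and each $c$.

For each span we store the $x$-coordinate of its $\ceil{(1+\gamma_c)^i}$'th
point from the left, for all $i\ge0$ for which this point exists. These
$O(h/\gamma_c)$ coordinates are kept with their ranks in a predecessor
structure. Suppose that $\kappa$ points of the span have $x$-coordinate
smaller than $x$. A search for $x$ detects whether $\kappa=0$, and otherwise
returns the largest stored rank that is at most $\kappa$. If $i$ is maximal
with $(1+\gamma_c)^i\le\kappa$, then
\[
(1-\gamma_c)\kappa\ \le\ \kappa/(1+\gamma_c)\ \le\ \ceil{(1+\gamma_c)^i}\ \le\ \kappa\;.
\]
Thus the search returns an integer between $(1-\gamma_c)\kappa$ and $\kappa$.
A symmetric structure estimates the number of points with $x$-coordinate at
least $x$.

For one checkpoint and one $c$, the segments take $O(n/h^2)$ bits, and the
spans take $O((hn/M_c)\cdot(h/\gamma_c)\cdot h)=O(n/h^3)$ bits. Dictionaries
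for finding the structure of a segment or span fit within the same bounds.
Over all checkpoints and all $c$ this is $O(n)$ bits. Together with the base
tree and Lemmas~\ref{lem:compare} and~\ref{lem:short}, the space is
$n\lg n+O(\eta\,n\lg n)$ bits. Every component can be built from its
definition in expected polynomial time.

\subsection{Emptiness and Counting Queries}
\label{sec:query}

Write $R=[x_1,x_2)\times[y_1,y_2)$ with $0\le x_1<x_2\le n$ and
$0\le y_1<y_2\le n$. We first show how to compute, for a given
$c\le c_{\max}$, an integer $k_c$ with $(1-\gamma_c)k\le k_c\le k$.

Let $a$ be the largest checkpoint with $a\le\lcp(x_1,x_2)$, and let $v$ be the
node on level $a$ whose slab contains $x_1$ and $x_2$. By
Lemma~\ref{lem:short} we find the run $C$ of the points of $v$ with
$y$-coordinate in $[y_1,y_2)$. On level $a'=\min\{a+g,h\}$, the coordinates
$x_1$ and $x_2$ lie in the slabs of distinct nodes $u_1$ and $u_2$. For
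$i=1,2$ we descend from $C$ towards $x_i$. This gives the run $C_i$ of the
points of $C$ in $u_i$, and the number $n_i$ of points of $C$ to the left of
$I_{u_i}$. Then
\begin{equation}
\label{eq:split}
k\ =\ (n_2-n_1-|C_1|)\ +\ |\{p\in C_1:p.x\ge x_1\}|\ +\ |\{p\in C_2:p.x<x_2\}|\;.
\end{equation}
The first term counts the points of $C$ strictly between the two slabs. It is
non-negative and known exactly.

If $a'=h$, the other two terms are $|C_1|$ and $0$. Otherwise $a'$ is a
checkpoint, and each $C_i$ splits into at most two spans and at most two end
pieces, each end piece lying within one $c$-segment. We count exactly in the
end pieces by Lemma~\ref{lem:short} or Lemma~\ref{lem:grid}, and we estimate
the counts in the spans. We have now written~(\ref{eq:split}) as a sum of
non-negative terms, each computed exactly or underestimated by at most a
$\gamma_c$ fraction. The sum of the computed values is the required $k_c$. The
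cost is $O(2^c\lg\lg n)$ time plus $O(2^c)$ comparisons, which is
$O(2^c\lg\lg n)$ time in all.

To answer the query $(R,\gamma)$, first compute $k_0$ in $O(\lg\lg n)$ time.
Since $k/2\le k_0\le k$, this settles the case $\gamma=1/2$. In general, let
$\gamma'=\max\{\gamma,1/(2k_0+1)\}$, and let $c$ be the least index such that
$\gamma_c\le\gamma'$ or $c=c_{\max}$. We return $k_c$. If $\gamma_c\le\gamma$,
this answer is accurate enough. Otherwise $\gamma_c\le1/(2k_0+1)$ or
$\gamma_c<1/n$. In both cases $\gamma_ck<1$, so $k_c=k$. By the minimality of
$c$ we have $2^c=O(1+\lg(1/\gamma')/\lambda)$. Since
$1/\gamma'\le\min\{2k+1,1/\gamma\}$ and $\lambda\ge\eta(\lg\lg n)^2$, this
gives the time bound of Theorem~\ref{thm:main}.

\paragraph{Failure Probability.}

Consider the \emph{ideal} execution of a query, in which every test compares
the two rectangles themselves. This is the execution analyzed above, and it
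does not depend on $\varphi$. It makes $O(2^{c_{\max}})=O(h)$ comparisons and
hence $O(h\lg h)$ tests. The real execution is identical to it unless one of
these tests is a false match. By Lemma~\ref{lem:hash} and a union bound, that
has probability at most
\begin{equation}
\label{eq:fail}
O(h\lg h)\cdot2^{1-b}\ \le\ h^2\,2^{-b}\;,
\end{equation}
which is at most $2^{-\lambda}\le2^{-\eta(\lg\lg n)^2}$. After a false match
the algorithm may compute meaningless positions. We let it stop and return $0$
if it attempts an invalid access, or if the computation of some $k_c$ exceeds
its time bound. This completes the proof of Theorem~\ref{thm:main}.

The guarantee extends to queries chosen after seeing earlier answers. The
ideal answers do not depend on $\varphi$, so neither does the sequence of
queries that they lead to. Hence $m$ such queries are all answered correctly
with probability at least $1-m2^{-\lambda}$.

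\section{Smaller Failure Probability}
\label{sec:error}

Longer fingerprints force the stations further apart, and following a point
between stations then dominates the time. With $O(n)$ words we can speed up
this step using skip pointers of a constant number of lengths, as
in~\cite{CLP11}.

\begin{theorem}
\label{thm:error}
  Let $0<\eps\le1$ be a constant and let $1/n\le\delta\le1/2$. With $O(n)$
  words and failure probability at most $\delta$, the queries of
  Theorem~\ref{thm:main} can be answered in time
  \[
  O\left(\bigl(\lg\lg n+\lg^\eps(1/\delta)\bigr)
  \left(1+\frac{\lg\min\{k+2,1/\gamma\}}{(\lg\lg n)^2}\right)\right).
  \]
\end{theorem}

\begin{proof}
Use the data structure of Section~\ref{sec:upper} with $\eta=1$, but apply
Lemma~\ref{lem:compare} with $b=\ceil{\lg(1/\delta)}+2\ceil{\lg h}$ and
$s=\min\{h,d\ceil{b/d}\}$. Since $b=O(s)$, the lemma uses $O(nh)$ bits.
By~(\ref{eq:fail}) the failure probability is at most $\delta$. A query takes
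$O(2^c\lg\lg n)$ time plus $O(2^c)$ comparisons, with $c$ as in
Section~\ref{sec:query}. It therefore suffices to achieve $\tau=O(s^\eps)$
with $O(nh)$ bits.

Store Lemma~\ref{lem:box} for every level, which takes
$O((h/d)\,n\lg h)=O(nh)$ bits. Let $f=\ceil{s^\eps}$. For each length
$\ell=df^e$ with $1\le e\le\ceil{1/\eps}$, and each multiple $a$ of $\ell$
with $a+\ell\le h$, we connect levels $a$ and $a+\ell$ in both directions.

\begin{description}
\item[Down.] Entry $\pos_a(p)$ of an array holds bits $a+1,\dots,a+\ell$ of
  $p.x$, the value $j_{a+\ell}(p)$, and the offset of $p$ on level $a+\ell$.
  By~(\ref{eq:mono}), this entry and $\Bx_a(p)$ determine $\Bx_{a+\ell}(p)$,
  and hence $\pos_{a+\ell}(p)$. The array has $O(n(\ell+\lg h))=O(n\ell)$
  bits.

\item[Up.] For each $p$, concatenate the first $a+\ell$ bits of $p.x$ with the
  last $h-a$ bits of $\pos_a(p)$. By~(\ref{eq:pos}) this number determines
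  $\pos_a(p)$. These numbers increase along $L_{a+\ell}$ and are smaller than
  $2^{h+\ell}\le n2^{d+\ell}$, so Lemma~\ref{lem:bits} stores them in
  $O(n\ell)$ bits.
\end{description}

Each jump takes $O(1)$ time, and each of the $O(1)$ lengths costs $O(nh)$
bits. Jumps of length $d$ are provided by Lemma~\ref{lem:tree}. Now consider
levels $a$ and $a'$ with $|a-a'|\le s$, and partition the interval between
them into maximal aligned intervals of the available lengths. The largest
length is at least $s$, so it occurs at most once. Every other length occurs
fewer than $2f$ times. Hence $\tau=O(f)=O(s^\eps)$.
\end{proof}

In particular, the optimal query times are attained in linear space with
failure probability $2^{-(\lg\lg n)^c}$, for any constant $c$.

\end{document}
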